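# Decay of Excited States in Non-Relativistic Quantum Electrodynamics at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study atoms and molecules minimally coupled to the quantized radiation field, with an ultraviolet cutoff and smeared Coulomb interactions. For every nonzero charge, the spectrum between the ground state energy and the ionization threshold is shown to be purely absolutely continuous, provided the cutoff does not vanish at the frequencies concerned. In particular, no excited state in this range survives as an eigenvalue. Neither smallness of the coupling nor a Fermi Golden Rule condition is assumed. For the massless spin-boson model the same conclusion holds at all energies above the ground state energy.

## 1. Introduction and results

### 1.1. General remarks

An embedded eigenvalue is expected to dissolve under a perturbation of size $\epsilon$, leaving a state that decays at a rate
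$$\Gamma=\epsilon^2\gamma+o(\epsilon^2),$$
with $\gamma$ given by the Fermi Golden Rule. The time dependent theory of Soffer and Weinstein [SW] establishes the decay law when $\gamma>0$. Costin and Soffer [CS] pointed out that this condition can be difficult to check, and showed that any $\Gamma>0$ suffices if the unperturbed resolvent is regular enough. Two questions remain: whether $\Gamma$ is in fact positive, and what happens when the coupling is not small.

We answer the qualitative form of both questions for the problem in which the Golden Rule originated, the emission of light by an atom. Photons are massless, so every excited level is embedded in the continuous spectrum of the coupled system.

For small charge, and under a Golden Rule condition, Bach, Fröhlich and Sigal [BFS] and Bach, Fröhlich, Sigal and Soffer [BFSS] proved that excited levels dissolve and that the spectrum near them is absolutely continuous. Fröhlich, Griesemer and Sigal [FGS] treated a neighborhood of the ground state energy, again for small charge. Weak coupling results for the spin-boson and related models include [HS, DJ].

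At arbitrary coupling, a ground state exists under a binding condition [GLL], and states below the ionization threshold are exponentially localized [Gr]. For confined systems coupled linearly to the field, Georgescu, Gérard and Møller [GGM] proved the absence of singular continuous spectrum and the local finiteness of the point spectrum. To our knowledge, excited eigenvalues have not previously been excluded at arbitrary coupling, even for the spin-boson model.

### 1.2. Outline of new results

The results go beyond this work in three directions.

First, the charge is arbitrary. There is no unperturbed problem in the proof.

Second, no transition matrix element is assumed to be nonzero. The theorem covers levels whose one-photon decay is forbidden, and the highly excited levels that accumulate at the ionization threshold.

Third, singular continuous spectrum is excluded by the same argument as point spectrum. We use neither a Mourre estimate nor dilation analyticity.

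The idea is to use the emission amplitudes for all numbers of photons together. For a state in the singular spectral subspace they must all vanish. We show that only a ground state can have this property.

Several ingredients have precedents. The pull-through formula and the asymptotic annihilation operators are standard, and we use the latter through Kato's notion of smoothness [K]. The localization estimates are essentially those of [Gr]. The continuation from emission to absorption is the crossing symmetry of dispersion theory, and its high frequency limit is the familiar fact that X-rays scatter from the charge density. Deducing a ground state property from stability is in the spirit of Haag, Kastler and Trych-Pohlmeyer [HKT], although their hypotheses and method are not used.

## 2. Main results

Let $\mathcal F$ be the symmetric Fock space over $L^2(\mathbb R^3\times\{1,2\})$, and let $H_f=d\Gamma(|k|)$. With real orthonormal polarization vectors $\mathbf e_1(k),\mathbf e_2(k)\perp k$, put
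$$A(y)=\sum_{\lambda=1,2}\int g(|k|)\,\mathbf e_\lambda(k)\big(e^{ik\cdot y}a_\lambda(k)+e^{-ik\cdot y}a_\lambda^*(k)\big)\,dk,\qquad g(\omega)=\frac{\kappa(\omega)}{\sqrt{2\omega}} .$$
The charge is included in the cutoff function $\kappa$. For $N$ electrons with positions $x=(x_1,\dots,x_N)$, the Hamiltonian is
$$H=\sum_{l=1}^N v_l^2+V(x)+H_f,\qquad v_l=p_l+A(x_l),\quad p_l=-i\nabla_{x_l}. \tag{1}$$

Fix an irreducible unitary representation $\pi$ of the permutation group $S_N$ on $\mathbb C^d$. We let $H$ act on
$$\mathcal H=\{u\in L^2(\mathbb R^{3N};\mathbb C^d\otimes\mathcal F):\ u(\sigma x)=\pi(\sigma)u(x)\text{ for }\sigma\in S_N\}.$$
It is defined through its quadratic form $h$, which is closed for every charge (Lemma 3). The ground state energy and the ionization threshold are
$$E_0=\inf\operatorname{spec}H,\qquad \Sigma=\lim_{R\to\infty}\inf\{h(u):\ \|u\|=1,\ u=0\text{ for }|x|<R\}.$$

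### 2.1. Hypotheses

**(H1)** $\kappa$ is real and measurable, and $\omega^n\kappa(\omega)$ is bounded for every $n\ge0$.

**(H2)** For some $\Lambda\in(0,\infty]$, $\kappa$ is continuous and nowhere zero on $(0,\Lambda)$.

**(H3)** $V$ is real, permutation invariant and smooth, and is bounded together with each of its derivatives.

**Remarks.**

(i) A Gaussian cutoff has $\Lambda=\infty$. A sharp cutoff at $\Lambda$ is also allowed. Physically, $\Lambda$ is far larger than $\Sigma-E_0$.

(ii) (H3) holds for the Coulomb energy of electrons and fixed nuclei whose charges are smeared by the cutoff, as in the Pauli–Fierz Hamiltonian of [Sp].

(iii) There is no Zeeman term in (1), so total spin is conserved. The Hilbert space of $N$ spin-$\frac12$ fermions is a direct sum of spaces $\mathcal H$ as above, and each must be considered separately.

**Theorem 1.** *Assume (H1)–(H3), and let $E_*=\min(\Sigma,E_0+\Lambda)$. Then:*

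*a) The spectrum of $H$ in $(E_0,E_*)$ is purely absolutely continuous. In particular, $H$ has no eigenvalue there.*

*b) Let $P_0$ be the projection onto $\ker(H-E_0)$. For $u\in\operatorname{Ran}1_{(-\infty,E_*)}(H)$ and $u'\in\mathcal H$,*
$$\langle u',e^{-itH}u\rangle-e^{-itE_0}\langle u',P_0u\rangle\longrightarrow0\qquad(t\to\pm\infty).$$

Part b) follows from a) and the Riemann–Lebesgue lemma.

### 2.2. Sketch of the proof of Theorem 1

Let $P$ be the projection onto the singular spectral subspace of $H$ below some $E<E_*$. The operators $a(k_1)\cdots a(k_n)P$ satisfy a recursion, (7) below, whose solution would in general be singular at the frequencies that conserve energy. Proposition 7 shows that it has no such singularities.

We then continue the frequencies of two photons to $\pm\infty$, keeping their sum fixed. In the limit the pair acts as a single insertion of the charge density, with independent frequency and momentum. The recursion therefore has no singularities for such insertions either (Proposition 8).

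For density insertions, the recursion is solved by a Laplace transform of time ordered products. Uniqueness of the Laplace transform shows that no such product can lower the energy of a vector in $\operatorname{Ran}P$ (Proposition 9). These products act irreducibly (Lemma 10), so $\operatorname{Ran}P$ consists of ground states.

### 2.3. Further results

Consider, on $\mathbb C^2\otimes\mathcal F(L^2(0,\infty))$, the spin-boson Hamiltonian
$$H_{\rm sb}=\Delta\sigma_1+d\Gamma(\omega)+\sigma_3\big(a(g)+a^*(g)\big),\qquad \Delta\in\mathbb R\setminus\{0\}.$$

**Theorem 2.** *Let $g$ be real, continuous and nowhere zero on $(0,\infty)$, with $\int(\omega^{-1}+\omega^n)g^2\,d\omega<\infty$ for every $n\geq0$. Then the spectrum of $H_{\rm sb}$ above its infimum is purely absolutely continuous.*

The proof is in §5.3.

## 3. Regularity, localization and the resolvent

Photon modes with $\kappa(|k|)=0$ form a free tensor factor. The field energy of that factor is nonnegative, and absolutely continuous on the complement of its vacuum. Removing it changes neither $E_0$, nor $\Sigma$, nor the singular spectrum. We therefore keep only the modes with $\kappa\neq0$.

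For $m\in\mathbb Z$ and $\delta\in\mathbb R$, let $\mathcal H^m$ be the scale of spaces with norms
$$\|u\|_m=\|(1+p^2+H_f)^{m/2}u\|,$$
and put $\mathcal H^m_\delta=e^{-\delta\langle x\rangle}\mathcal H^m$, where $\langle x\rangle^2=1+|x|^2$. The first lemma holds without the symmetry constraint on $u$.

**Lemma 3.** *For all $m\in\mathbb Z$:*

*(i) $v_l:\mathcal H^{m+1}\to\mathcal H^m$ is bounded. Multiplication by a smooth function that is bounded with all its derivatives is bounded on $\mathcal H^m$.*

*(ii) For large $C$, $H+C:\mathcal H^{m+2}\to\mathcal H^m$ is an isomorphism.*

*(iii) If $m\ge0$, then $\|e^{ik\cdot x_l}u\|_{-m}\le C_m|k|^{-m}\|u\|_m$.*

*Proof.* The standard bounds on creation and annihilation operators give $\|A(x_l)u\|\le C\|(H_f+1)^{1/2}u\|$. Since $\|p_lu\|\le\|v_lu\|+\|A(x_l)u\|$, the form $h+C$ is equivalent to $\|\cdot\|_1^2$. This is (ii) for $m=-1$.

The commuting groups $e^{ib\cdot p}$ and $e^{itH_f}$ are isometric on every $\mathcal H^m$. Conjugation by them translates $V$ and multiplies the form factor of $A$ by a phase. By (H1) and (H3), the conjugates of $v_l:\mathcal H^1\to\mathcal H^0$ and $H:\mathcal H^1\to\mathcal H^{-1}$ are norm smooth in $(b,t)$. Hence so are the conjugates of $(H+C)^{-1}$.

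For $j\geq0$, a vector $u$ belongs to $\mathcal H^{m+2j}$ exactly when $p^\alpha H_f^iu\in\mathcal H^m$ for $|\alpha|+2i\le2j$. By the Leibniz rule,
$$v_l:\mathcal H^{2j+1}\to\mathcal H^{2j},\qquad (H+C)^{-1}:\mathcal H^{2j-1}\to\mathcal H^{2j+1}.$$
Duality and interpolation give the other indices. Multiplication operators are treated in the same way. Finally, (iii) follows from $\langle p_l+k\rangle\langle p_l\rangle\ge|k|/2$. $\square$

In particular, bounded functions of $H$ are bounded on every $\mathcal H^m$. For the rest of the proof we fix
$$E_0<E<E_*,\qquad E<E'<\Sigma,\qquad E-E_0<w_*<\Lambda,$$
and write $P'=1_{(-\infty,E']}(H)$ and $Q=1-P'$.

**Lemma 4.** *There is $\delta_0>0$ such that, for $|\delta|,|\delta'|\le\delta_0$ and all $m,m'$:*

*(i) $P':\mathcal H^m_\delta\to\mathcal H^{m'}_{\delta'}$ is bounded.*

*(ii) $(H-\lambda)^{-1}Q$ is bounded on $\mathcal H^m_\delta$, and holomorphic in $\lambda$, for $\operatorname{Re}\lambda<E'$.*

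*Proof.* Choose $E''\in(E',\Sigma)$. The IMS localization formula gives a radial $\chi\in C_0^\infty(\mathbb R^{3N})$ with $\widetilde H:=H+\chi\ge E''$. Take $\delta_0^2<E''-E'$.

The operator $e^{\delta\langle x\rangle}\widetilde He^{-\delta\langle x\rangle}$ has real part at least $E''-\delta^2$. It differs from $H$ by an operator mapping $\mathcal H^{m+1}$ to $\mathcal H^m$ for all $m$. Consequently
$$\|e^{-\tau\widetilde H}\|_{\mathcal H^0_\delta\to\mathcal H^0_\delta}\le e^{-\tau(E''-\delta^2)},$$
and, by Lemma 3 and bootstrapping, $(\widetilde H-\lambda)^{-1}$ maps $\mathcal H^m_\delta$ to $\mathcal H^{m+2}_\delta$ when $\operatorname{Re}\lambda\le E'$.

The formula
$$P'=\int_0^\infty e^{-\tau\widetilde H}\chi\, e^{\tau H}P'\,d\tau$$
shows that $P'$ maps $\mathcal H$ to $\mathcal H^0_{\delta_0}$. Iterating the identity
$$P'=(\widetilde H-\lambda)^{-1}\big(P'(H-\lambda)+\chi\big)P'$$
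shows that it maps $\mathcal H$ to every $\mathcal H^m_{\delta_0}$. Since $P'=P'P'^*$, (i) follows.

For $\delta\ge0$, (ii) follows from (i) and
$$(H-\lambda)^{-1}Q=(\widetilde H-\lambda)^{-1}\big(Q+\chi(H-\lambda)^{-1}Q\big).$$
For $\delta<0$ it follows by duality. $\square$

Let $P$ be the projection onto the singular (point and singular continuous) spectral subspace of $H$ in $[E_0,E]$. Let $\mathcal B^m_\delta$ be the space of bounded operators from $\operatorname{Ran}P$ to $\mathcal H^m_\delta$. By Lemma 4, $P\in\mathcal B^m_{\delta_0}$ for all $m$. Define
$$U_tX=e^{itH}Xe^{-itH},\qquad \mathcal LX=HX-XH.$$
The factor $H$ on the right is bounded, since it acts on $\operatorname{Ran}P$. For non-real $z$, the equation $(\mathcal L+z)X'=X$ has the unique solution
$$X'=\mathcal R(z)X=-i\int_0^{\pm\infty}e^{itz}U_tX\,dt,\qquad \pm\operatorname{Im}z>0, \tag{2}$$
in $\mathcal B^m_0$.

**Lemma 5.** *(i) For non-real $z$,*
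$$\|\mathcal R(z)\|_{\mathcal B_0^m\to\mathcal B_0^m}\le \frac{C_m}{|\operatorname{Im}z|},\qquad \|\mathcal R(z)\|_{\mathcal B_0^m\to\mathcal B_0^{m+2}}\le C_m\frac{1+|z|}{|\operatorname{Im}z|}.$$

*(ii) For $|\delta|\le\delta_0$ and non-real $z$ with $\operatorname{Re}z>0$, $\mathcal R(z)$ acts on $\mathcal B^m_\delta$, holomorphically in $z$ and consistently in $m,\delta$. Its norm is $O(1/|\operatorname{Im}z|)$, locally uniformly in the right half-plane.*

*Proof.* The first bound follows from (2). The second follows from it and from $(H+C)X'=X+X'(H+C-z)$.

For (ii), write $X=P'X+QX$. The first term is handled by (i) and Lemma 4(i). For the second, use Lemma 4(ii) in
$$\mathcal R(z)QX=\frac1{2\pi i}\oint (H+z-\lambda)^{-1}Q\,X\,(\lambda-H)^{-1}\,d\lambda ,$$
where the contour surrounds $[E_0,E]$ inside $\operatorname{Re}\lambda<E'$. For $\delta<0$ these formulas define the extension of $\mathcal R(z)$. $\square$

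We also need a criterion for a cut to be removable.

**Lemma 6.** *Let $D$ be the closed disc of radius $r$ about $w_0\in\mathbb R$. Let $\Psi$ be a Banach space valued function, holomorphic near $D$ off the real axis, with $\|\Psi(z)\|\le M/|\operatorname{Im}z|$. Put $b(z)=(z-w_0)^2-r^2$ and*
$$I_n(\Psi)=\oint_{\partial D}b(z)z^n\Psi(z)\,dz,\qquad n\ge0. \tag{3}$$
*If $\Psi$ continues holomorphically to a neighborhood of $D$, then all $I_n$ vanish. If all $I_n$ vanish, then $\Psi$ continues to the interior of $D$, where*
$$\Psi(z)=\frac1{2\pi i\,b(z)}\oint_{\partial D}\frac{b(z')\Psi(z')}{z'-z}\,dz'. \tag{4}$$

*Proof.* The first assertion is Cauchy's theorem. On $\partial D$ we have $|b(z)|=2r|\operatorname{Im}z|$, so $b\Psi$ is bounded there. If all $I_n$ vanish, its Cauchy integral equals its Poisson integral, which has boundary values $b\Psi$ on the two open arcs. It therefore agrees with $b\Psi$ on both half-discs. $\square$

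We apply this to $\Psi(z)=\mathcal R(z)R(z)$ with $R$ holomorphic near $D$. By (3) and (4), removability of the cut is preserved under uniform limits of $R$, and under analytic continuation in any further parameter on which $R$ depends.

## 4. The emission amplitudes

### 4.1. Definition of dark sets

A *mode* $j$ has a frequency $\omega_j>0$ and is of one of two types.

A *photon mode* also has orthonormal vectors $\theta_j,\varepsilon_j\in\mathbb R^3$, its direction and polarization. For photon modes $i\ne j$, set
$$G_j=2\sum_l e^{-i\omega_j\theta_j\cdot x_l}\,\varepsilon_j\cdot v_l,\qquad G_{ij}=2\,\varepsilon_i\cdot\varepsilon_j\sum_l e^{-i(\omega_i\theta_i+\omega_j\theta_j)\cdot x_l}. \tag{5}$$
Since $\varepsilon_j\perp\theta_j$, the two factors in each term of $G_j$ commute.

A *density mode* also has a momentum $q_j\in\mathbb R^3$ with $|q_j|>w_*$. For it we set
$$G_j=\rho(q_j),\qquad \rho(q)=\sum_le^{-iq\cdot x_l},\qquad G_{ij}=0 . \tag{6}$$

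For a finite set $S$ of modes, write $\omega_S=\sum_{j\in S}\omega_j$. Let $\mathcal P_S$ be the real analytic manifold of their parameters, restricted by $\omega_S<w_*$. Consider the recursion
$$\Psi_\emptyset=P,\qquad (\mathcal L+\omega_S)\Psi_S=R_S:=-\sum_{j\in S}G_j\Psi_{S\setminus j}-\sum_{\{i,j\}\subset S}G_{ij}\Psi_{S\setminus\{i,j\}} . \tag{7}$$

**Definition.** The set $S$ is *dark* if (7) has solutions $\Psi_T$ on $\mathcal P_T$, for all $T\subset S$, that are real analytic with values in $\mathcal B^m_\delta$ for every $m$ and every $0\le\delta<\delta_0$.

Such solutions are unique, since their continuations to non-real $\omega_T$ equal $\mathcal R(\omega_T)R_T$.

Suppose that all proper subsets of $S$ are dark. Then $R_S$ is real analytic in all these spaces, because a small imaginary part in the parameters costs only a small change of $\delta$. Take local analytic coordinates $(w,\xi)$ on $\mathcal P_S$ with $w=\omega_S$. Lemmas 5 and 6 give the following criterion.

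**(D)** *$S$ is dark if, for each real $\xi$, the function $z\mapsto\mathcal R(z)R_S(z,\xi)$ continues holomorphically across the real axis.*

Indeed, the integrals (3) then vanish for real $\xi$, hence for nearby complex $\xi$, and (4) is jointly holomorphic. It suffices to check (D) in one space $\mathcal B^m_\delta$, even with $\delta<0$, since the integrals (3) do not depend on the space.

### 4.2. Photon modes

**Proposition 7.** *Every finite set of photon modes is dark.*

*Proof.* Put $a_j=\sum_\lambda\big(\varepsilon_j\cdot\mathbf e_\lambda(k_j)\big)a_\lambda(k_j)$, where $k_j=\omega_j\theta_j$, and define
$$Y_S=\prod_{j\in S}\frac{a_j}{g(\omega_j)}\;P .$$
The operator $P$ maps into every $\mathcal H^m$, and $\sum_\lambda\int|k|\,\|a_\lambda(k)u\|_m^2\,dk\le\|u\|_{m+1}^2$. Together with (H2), this gives
$$\int_K\|Y_Su\|_m^2\le C_{K,m}\|u\|^2\qquad\text{for compact }K\subset\mathcal P_S . \tag{8}$$
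The commutation relations
$$a_jH=(H+\omega_j)a_j+g(\omega_j)G_j,\qquad [a_i,G_j]=g(\omega_i)G_{ij},\qquad [a_i,G_{jj'}]=0$$
hold on $\bigcap_m\mathcal H^m$ after smearing. They show that the $Y_S$ satisfy (7) as distributions in the parameters.

We prove by induction on $|S|$ that $S$ is dark and that $Y_S=\Psi_S$ as distributions. Assume this for proper subsets, so that $R_S$ is analytic.

For a test function $f$ supported in a coordinate patch $(w,\xi)$, write $Y[f]=\int fY_S$ and $R[f]=\int fR_S$. Then $\mathcal LY[f]+Y[wf]=R[f]$. Therefore $Z_f(t):=U_tY[e^{itw}f]$ satisfies
$$\frac{d}{dt}Z_f(t)=iU_tR[e^{itw}f]. \tag{9}$$
Since $R_S$ is smooth in $w$, the right side decays faster than any power of $t$. Hence the norm limits $Z_f^\pm=\lim_{t\to\pm\infty}Z_f(t)$ exist.

We claim that $Z_f^\pm=0$. By (8) and Plancherel's theorem in $w$, for $u\in\operatorname{Ran}P$,
$$\int_{\mathbb R}\|Z_{e^{isw}f}(t)u\|^2\,ds=\int_{\mathbb R}\big\|Y[e^{i(t+s)w}f]\,e^{-itH}u\big\|^2\,ds\le C_f\|u\|^2 .$$
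Also $Z_{e^{isw}f}(t)=U_{-s}Z_f(t+s)$. Letting $t\to\pm\infty$ and using Fatou's lemma, we obtain
$$\int_{\mathbb R}\|Z_f^\pm e^{isH}u\|^2\,ds<\infty .$$
Thus, for each $u'$, the function $\langle u',Z_f^\pm e^{isH}u\rangle$ is square integrable in $s$. It is also the Fourier transform of a singular measure, because $u\in\operatorname{Ran}P$. So it vanishes, which proves the claim.

Integrating (9), and using (2) and dominated convergence, we find for both signs
$$Y[f]=-i\int_0^{\pm\infty}U_tR[e^{itw}f]\,dt=\lim_{\beta\downarrow0}\int f(w,\xi)\,\mathcal R(w\pm i\beta)R_S(w\pm i\beta,\xi)\,dw\,d\xi .$$
The distributional boundary values from the two half-planes therefore agree, and equal $Y_S$. After integration against any test function of $\xi$, the function $\mathcal R(z)R_S(z,\xi)$ thus continues across the real axis. The integrals (3) are continuous in $\xi$, so they vanish for each $\xi$. Criterion (D) applies, and $Y_S=\Psi_S$. $\square$

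### 4.3. Density modes

**Proposition 8.** *Every finite set of modes is dark.*

*Proof.* We use induction on the number of density modes and, for a given number, on the size of the set. Proposition 7 starts the induction.

Write the set as $S\cup\{*\}$, where $*$ is a density mode with parameters $(\Omega,q)$. Its proper subsets are dark. So is $S\cup\{1,2\}$, where $1,2$ are two new photon modes.

The map $(\Omega,\theta,q_\perp)\mapsto(\Omega,\Omega\theta+q_\perp)$, with $|\theta|=1$ and $0\ne q_\perp\perp\theta$, is a submersion onto $\{|q|>\Omega\}$. An analytic solution in the variables $(\Omega,\theta,q_\perp)$ descends to one in $(\Omega,q)$ by local sections. It therefore suffices to verify (D) with $\theta$, $q_\perp$ and the real parameters of $S$ fixed, and with $\Omega$ varying near a real point $\Omega_0$.

Let $\varepsilon$ be a unit vector orthogonal to $\theta$ and $q_\perp$. For large $\nu$, give the new photons the parameters
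$$\omega_1=\zeta,\quad \theta_1=\frac{\theta-q_\perp/\nu}{|\theta-q_\perp/\nu|},\qquad \omega_2=\Omega-\zeta,\quad\theta_2=\theta,\qquad \varepsilon_1=\varepsilon_2=\varepsilon .$$
We abbreviate $T\cup\{1\}$ to $T1$, and similarly for other unions.

Fix $\delta\in(0,\delta_0)$. For $T\subset S$, the functions $\Psi_{T1},\Psi_{T2},\Psi_{T12}$ are holomorphic in a complex neighborhood of $(\zeta,\Omega)=(\Omega_0/2,\Omega_0)$. This neighborhood can be chosen independently of large $\nu$, since $\theta_1\to\theta$.

Choose $0<\eta<\delta/4$, and a disc $D$ about $\Omega_0$ of radius less than $\eta/4$, so small that the neighborhood contains $\{|\zeta-\Omega_0/2|\le2\eta\}\times D$. Let $\mathcal O$ be the strip $|\operatorname{Im}\zeta-\eta|<\eta/2$.

*Step 1: one of the two photons.* On $\mathcal O\times D$, the imaginary parts of $\omega_1$ and $\omega_2$ have absolute value between $\eta/4$ and $\delta/2$. For $T\subset S$, the operators $\Psi_T$ belong to every $\mathcal B^m_\delta$. Hence $G_1\Psi_T$ and $G_{1j}\Psi_{T\setminus j}$ are holomorphic on $\mathcal O$ with values in every $\mathcal B_0^m$. The vertices belonging to $S$ have real parameters and lose at most one order in $m$. Thus
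$$\Psi_{T1}=\mathcal R(\omega_T+\zeta)R_{T1}$$
recursively continues $\Psi_{T1}$ to $\mathcal O$, with values in every $\mathcal B^m_0$. In the same way $\Psi_{T2}$ continues to $\mathcal O\times D$.

We claim that at $\zeta=-\nu+i\eta$, uniformly for $\Omega\in D$,
$$\|\Psi_{T1}\|_{\mathcal B_0^{-m}}+\|\Psi_{T2}\|_{\mathcal B_0^{-m}}\le C_m\nu^{-m-1}\qquad(m\ge0). \tag{10}$$
Use induction on $|T|$. The terms $G_1\Psi_T$ and $G_{1j}\Psi_{T\setminus j}$ in $R_{T1}$ are sums over $l$ of $e^{i\nu\theta_1\cdot x_l}$ times operators bounded, uniformly in $\nu$, in every $\mathcal B_0^{m'}$. By Lemma 3(iii), they are $O(\nu^{-m-2})$ in $\mathcal B_0^{-m-2}$.

The other terms of $R_{T1}$ are vertices of $S$ applied to $\Psi_{T'1}$ with $T'\subsetneq T$. They obey the same bound, by Lemma 3(i) and the inductive hypothesis with $m+1$ in place of $m$.

By Lemma 5(i), the resolvent gains two orders at the cost of a factor $O(\nu)$. This proves (10) for $\Psi_{T1}$. The proof for $\Psi_{T2}$ is the same.

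*Step 2: both photons.* We have
$$R_{T12}=-G_{12}\Psi_T-\sum_{j\in T}G_j\Psi_{(T\setminus j)12}-\sum_{\{i,j\}\subset T}G_{ij}\Psi_{(T\setminus\{i,j\})12}-\mathcal E_T, \tag{11}$$
where
$$\mathcal E_T=G_1\Psi_{T2}+G_2\Psi_{T1}+\sum_{j\in T}\big(G_{1j}\Psi_{(T\setminus j)2}+G_{2j}\Psi_{(T\setminus j)1}\big).$$
The exponentials in $\mathcal E_T$ are bounded by $e^{\delta\langle x\rangle/2}$, and the factors $\varepsilon\cdot v_l$ can be placed to their left. Hence $\mathcal E_T$ is holomorphic on $\mathcal O\times D$ with values in $\mathcal B^{-1}_{-\delta}$. By (10) with $m=0$,
$$\|\mathcal E_T\|_{\mathcal B^{-1}_{-\delta}}=O(\nu^{-1})\qquad\text{at }\zeta=-\nu+i\eta. \tag{12}$$

We now continue $\Psi_{T12}$ to $\mathcal O\times D$ by induction on $|T|$, with values in $\mathcal B^{-1-|T|}_{-\delta}$. At each step $D$ is shrunk by a fixed factor.

Given the continuation for smaller sets, (11) is holomorphic on $\mathcal O\times D$. By Lemma 5(ii), $\mathcal R(\omega_T+\Omega)R_{T12}$ is defined for non-real $\Omega$. Its integrals (3) in the variable $\Omega$ are holomorphic in $\zeta\in\mathcal O$. They vanish near $\zeta=\Omega_0/2+i\eta$, where the original holomorphic solution exists. They therefore vanish on all of $\mathcal O$, and (4) gives the continuation.

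*Step 3: the limit.* Set $\zeta=-\nu+i\eta$ and let $\nu\to\infty$. Then
$$\omega_1\theta_1+\omega_2\theta_2=\Omega\theta+\zeta(\theta_1-\theta)\longrightarrow\Omega\theta+q_\perp .$$
Since $\Psi_T$ is exponentially localized, $G_{12}\Psi_T\to2\rho(\Omega\theta+q_\perp)\Psi_T$ in $\mathcal B_0^0$, uniformly on $D$.

Compare (11) with (7) for $T\cup\{*\}$, and use (12). Induction on $|T|$, together with (4), gives
$$R_{T12}\to2R_{T*}\quad(T\subset S),\qquad \Psi_{T12}\to2\Psi_{T*}\quad(T\subsetneq S),$$
in $\mathcal B^{-1-|T|}_{-\delta}$, uniformly for $\Omega$ near $\Omega_0$. In particular, the integrals (3) for $\mathcal R(\omega_S+\Omega)R_{S*}$ are limits of integrals that vanish. This verifies (D). $\square$

## 5. The ground state property

### 5.1. Laplace transform of time ordered products

Let $\mathcal M$ be the set of $X\in\mathcal B_0^0$ that do not lower the energy:
$$1_{(-\infty,a)}(H)\,X\,1_{[a,\infty)}(H)=0\qquad\text{for all }a\in\mathbb R .$$
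This is a strongly closed subspace containing $P$. We need two properties of it.

First, if $X\in\mathcal M$ and $\tau\ge0$, then $e^{-\tau\mathcal L}X:=e^{-\tau H}Xe^{\tau H}$ belongs to $\mathcal M$. Dividing $[E_0,E]$ into intervals of length at most $\beta$ shows that $\|e^{-\tau\mathcal L}X\|\le C_\beta e^{\beta\tau}\|X\|$ for every $\beta>0$. Hence
$$\mathcal R(z)X=\int_0^\infty e^{-\tau z}e^{-\tau\mathcal L}X\,d\tau\qquad(\operatorname{Re}z>0), \tag{13}$$
and the right side is holomorphic in the whole right half-plane.

Second, if $\mathcal R(z)X$ continues holomorphically across $(0,w_*)$, then $X\in\mathcal M$. To see this, let $E_0\le a<b\le E$ and put
$$X'=1_{(-\infty,a]}(H)\,X\,1_{[b,\infty)}(H).$$
On operators of this form, $\mathcal L$ is bounded with spectrum in $[E_0-E,a-b]$. So $\mathcal R(z)X'$ is holomorphic off $[b-a,E-E_0]\subset(0,w_*)$ and vanishes at infinity. By assumption it is entire, and therefore $X'=0$.

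**Proposition 9.** *Let $G_j=\rho(q_j)$ with $|q_j|>w_*$. For all $n\geq1$ and all $\tau_j\ge0$,*
$$G_n\,e^{-\tau_{n-1}\mathcal L}\,G_{n-1}\cdots e^{-\tau_1\mathcal L}\,G_1P\in\mathcal M . \tag{14}$$

*Proof.* Assume the result for fewer than $n$ factors, and let $S=\{1,\dots,n\}$ be the corresponding set of density modes. For proper subsets of $S$, we may solve (7) by means of (13). This gives
$$R_S=(-1)^n\sum_{\sigma\in S_n}G_{\sigma(n)}\,\mathcal R(\omega_{\sigma(1)}+\dots+\omega_{\sigma(n-1)})\,G_{\sigma(n-1)}\cdots\mathcal R(\omega_{\sigma(1)})\,G_{\sigma(1)}P .$$

Let $\mathcal T=\{t\in\mathbb R^n:\max_jt_j=0\}$, which we identify with $\mathbb R^n/\mathbb R(1,\dots,1)$. On the sector $t_{\sigma(1)}<\dots<t_{\sigma(n)}=0$, put $\tau_i=t_{\sigma(i+1)}-t_{\sigma(i)}$ and
$$W(t)=G_{\sigma(n)}e^{-\tau_{n-1}\mathcal L}G_{\sigma(n-1)}\cdots e^{-\tau_1\mathcal L}G_{\sigma(1)}P .$$
By the inductive hypothesis, $W$ grows more slowly than any exponential. The $n!$ terms of $R_S$ combine into the single integral
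$$R_S(\omega)=(-1)^n\int_{\mathcal T}e^{\sum_j\omega_jt_j}\,W(t)\,dt, \tag{15}$$
which is holomorphic for $\operatorname{Re}\omega_j>0$.

Fix $w_0\in(0,w_*)$. Substitute $\omega_j=z/n+iy_j$, where $y\in\mathbb R^n$ and $\sum_j y_j=0$, so that $\omega_S=z$. Write $c(t)=\sum_jt_j/n$.

By Proposition 8, if $y$ is small, $\mathcal R(z)R_S$ is holomorphic in $z$ on a fixed small disc about $w_0$. Its integrals (3) therefore vanish. By (15), this says that for every $k\ge0$,
$$\int_{\mathcal T}e^{iy\cdot t}\,I_k\big(e^{zc(t)}\mathcal R(z)W(t)\big)\,dt=0 .$$
The function $t\mapsto I_k(\cdots)$ decays exponentially. So the left side is real analytic in $y$, and it vanishes for all $y$.

The functions $e^{iy\cdot t}$ with $\sum_jy_j=0$ are all the characters of $\mathbb R^n/\mathbb R(1,\dots,1)$. By uniqueness of the Fourier transform, and continuity in each sector,
$$I_k\big(e^{zc(t)}\mathcal R(z)W(t)\big)=0$$
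for all $k$ and all $t$ in the open sectors.

By Lemma 6, $\mathcal R(z)W(t)$ continues across the real axis near $w_0$. Since $w_0\in(0,w_*)$ was arbitrary, $W(t)\in\mathcal M$. This proves (14) for positive $\tau_j$, and continuity gives the rest. $\square$

### 5.2. Irreducibility and proof of Theorem 1

**Lemma 10.** *An orthogonal projection $B$ on $\mathcal H$ that commutes with $H$ and with all $\rho(q)$, $|q|>w_*$, equals $0$ or $1$.*

*Proof.* By analyticity in $q$, these functions $\rho(q)$ separate unordered configurations. They therefore generate the von Neumann algebra of all bounded symmetric functions of $x$. It follows that $B$ is multiplication by a measurable family of projections $B(x)$ on $\mathbb C^d\otimes\mathcal F$, with
$$B(\sigma x)=\pi(\sigma)B(x)\pi(\sigma)^{-1}.$$
Also, $B$ preserves $\mathcal H^1$, and $h(Bu,u')=h(u,Bu')$.

Let $F\in C_0^\infty$ be real and symmetric. Apply the last identity to $e^{isF}u$ and $e^{isF}u'$, and differentiate at $s=0$. We find that $B$ also commutes with the form
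$$\langle(\nabla F)u,vu'\rangle+\langle vu,(\nabla F)u'\rangle .$$

Let $O\subset\mathbb R^{3N}$ be a ball whose permuted copies have disjoint closures. Functions supported in $O$ extend uniquely, by symmetry, to elements of $\mathcal H$. Take $F$ equal to a coordinate function on $O$. We conclude that $B$ commutes with each component of each $v_l$, on elements of $\mathcal H^1$ compactly supported in $O$.

On such vectors $B$ therefore commutes with the kinetic energy form. It also commutes with $V$, and hence with the form of $H_f$. These vectors are a form core for $H_f$ over $O$, so $B$ commutes with $e^{itH_f}$ there.

Consequently $B$ commutes, on the same vectors, with
$$p_l+e^{itH_f}A(x_l)e^{-itH_f}.$$
As $t\to\infty$, the matrix elements of the second term tend to zero, by the Riemann–Lebesgue lemma. So $B$ commutes separately with $p_l$ and with $A(x_l)$.

Commutation with all $p_l$ means that the matrix elements of $B(x)$ have zero distributional gradient in $O$. The set of configurations with distinct positions is connected. Hence $B(x)$ is almost everywhere equal to a constant $B_0$. This projection commutes with $\pi$, with $H_f$, and, on $D(H_f^{1/2})$, with $A(y)$ for every $y$.

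In particular, $B_0$ preserves $\ker H_f=\mathbb C^d\otimes\text{vacuum}$. By Schur's lemma it equals $0$ or $1$ there. The form factors of the components of the $A(y)$ span a dense subspace of the one-photon space. So polynomials in these fields, applied to $\ker H_f$, are dense, and $B_0$ equals $0$ or $1$ everywhere. $\square$

*Proof of Theorem 1.* Suppose that $H$ has singular spectrum in $(E_0,E_*)$. We can then choose $E$, and some $E_1>E_0$, so that
$$\mathcal N=\operatorname{Ran}\big(P\,1_{[E_1,E]}(H)\big)\neq\{0\}.$$
Let $\mathcal K$ be the closed span of the vectors
$$e^{-\tau_nH}\rho(q_n)\cdots e^{-\tau_1H}\rho(q_1)u,\qquad n\ge0,\quad \tau_j\ge0,\quad |q_j|>w_*,\quad u\in\mathcal N .$$
The operators $e^{\tau H}$ map $\mathcal N$ onto itself. Proposition 9 therefore gives $\mathcal K\subset\operatorname{Ran}1_{[E_1,\infty)}(H)$.

On the other hand, $\mathcal K$ is invariant under $e^{-\tau H}$ and under $\rho(q)=\rho(-q)^*$. By Lemma 10, $\mathcal K=\mathcal H$. Thus $H\ge E_1>E_0$, a contradiction. $\square$

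### 5.3. Example: the spin-boson model

We prove Theorem 2. Take any $E$ above the ground state energy $E_0$, and any $w_*>E-E_0$. Let $\mathcal H^m$ be the scale of $(1+H_f)^{1/2}$, where $H_f=d\Gamma(\omega)$. The proof of Lemma 3(ii) applies to $H_{\rm sb}$. No spatial weights are needed, so we set $\delta=0$ throughout.

A mode is now just a frequency. The pull-through formula gives (7) with $G_j=\sigma_3$ and $G_{ij}=0$. The proof of Proposition 7 shows that every set of modes is dark. The vertex is bounded and independent of the frequency, so the proof of Proposition 9 applies directly, with $\sigma_3$ in place of $\rho(q)$.

It remains to check irreducibility. A projection $B$ commuting with $H_{\rm sb}$ and $\sigma_3$ commutes with
$$H_{\rm sb}-\sigma_3H_{\rm sb}\sigma_3=2\Delta\sigma_1 .$$
Hence $B=1\otimes B_0$. Comparing $H_{\rm sb}$ with $\sigma_1H_{\rm sb}\sigma_1$, we see that $B_0$ commutes with $H_f$ and with $a(g)+a^*(g)$.

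It therefore preserves the vacuum line, and commutes with the fields having form factors $e^{it\omega}g$. These form factors span a dense subspace, so $B_0$ is $0$ or $1$. The proof is completed as in §5.2. $\square$

### 5.4. Remarks on applications

Theorem 1 applies to any atom or molecule with fixed nuclei and smeared charges for which $E_0<\Sigma$; see [GLL, Gr] for this binding condition. In each spin sector, a state with energy below $E_*$ that is orthogonal to the ground states has a survival amplitude tending to zero. This is the non-perturbative form of the condition $\Gamma>0$ in [CS]. The proof gives no lower bound on $\Gamma$ and no rate of decay.

It is essential that the vertices form a family closed under adjoints. In the rotating wave approximation,
$$H=\Delta\sigma^+\sigma^-+H_f+\sigma^+a(g)+\sigma^-a^*(g),\qquad \Delta>0,$$
the emission vertex is $\sigma^-$. Here the lower level with no photons is always an eigenvector with eigenvalue $0$. It is an excited state as soon as $\int g^2\omega^{-1}d\omega>\Delta$.

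Two variants of (1) are not covered. Point Coulomb singularities limit the regularity used in (10). A Zeeman term contributes to the limit in Step 3 of Proposition 8 at the same order as $G_{12}$, and would require a finer expansion.
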